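\documentclass[11pt,a4paper,leqno]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\setlist[enumerate,1]{label=(\alph*),ref=(\alph*)}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\HM}{\mathscr{H}}
\newcommand{\Var}{\mathbf{V}}
\newcommand{\dens}{\boldsymbol{\Theta}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\uD}{\mathrm{D}}
\newcommand{\pr}[1]{{#1}_\natural}
\newcommand{\pp}[1]{{#1}_\natural^\perp}
\newcommand{\av}[1]{\langle #1 \rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
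\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lin}{span}

\title{Absolute continuity of the first variation\\ of a general varifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $m$~dimensional varifolds $V$ in open subsets of $\R^n$ whose first
variation is a Radon measure. We prove that $\|\delta V\|$ vanishes on every
set of $\HM^{m-1}$~measure zero and that $V$ has finite upper density at
$\|\delta V\|$~almost all points. The varifold need not be rectifiable, no
lower density bound is assumed, and the dimension and co-dimension are
arbitrary. The result is optimal, and for $m=n$ it reduces to a classical
property of functions of bounded variation. The proof combines the
monotonicity identity with an $L^2$~estimate for the Riesz transform of
$\|\delta V\|$. As an application we show that closed sets of
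$\HM^{m-1}$~measure zero are removable for stationary varifolds of finite flux.
\end{abstract}

\tableofcontents

\section{Introduction}

The first variation of a smooth $m$~dimensional surface consists of the mean
curvature and of a term carried by the $m-1$~dimensional boundary. Allard's
theory~\cite{All72} takes this as a definition: if the first variation of a
varifold $V$ is a Radon measure, its singular part is regarded as the boundary
of~$V$. Unlike the boundary of a current, it is not a cycle, and nothing in the
definition says how small a set it may occupy. We address the following
question.
\begin{quote}
\emph{Can $\|\delta V\|$ charge a set of $\HM^{m-1}$~measure zero?}
\end{quote}
For the boundary of a normal current the answer is negative;
see~\cite[4.1.20]{Fed69}. It is also negative for $m=n$, when $V$ is a
non-negative function of bounded variation and $-\delta V$ is its derivative;
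see~\cite[3.76]{AFP00}. Our main theorem (see~\ref{thm:main}) gives the same
answer for every varifold. In section~\ref{sec:appl} we apply it to removable
sets and to free boundaries.

Earlier work prescribes either the location of the boundary or some additional
structure. Allard~\cite{All75} derived a monotonicity formula along a given
$m-1$~dimensional submanifold of class $\mathscr C^{1,1}$, and
Bourni~\cite{Bou16} extended it to class $\mathscr C^{1,\alpha}$. Gr\"uter and
Jost~\cite{GJ86} treated varifolds meeting a smooth hypersurface orthogonally.
Mantegazza~\cite{Man96} proved a rectifiability theorem for the boundaries of
integral varifolds which have a generalised second fundamental form. The
related problem of extending a minimal variety across a small closed set goes
back to Harvey and Lawson~\cite{HL75}.

The closest work is that of De~Masi~\cite{DeM21} on varifolds with free
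boundary and mean curvature in $L^p$. For $1\le p\le m$ he showed that the
density is finite outside a set of Hausdorff dimension at most $m-p$; a
companion result on lower bounds is due to Menne~\cite{Men09}. Such an estimate
does not prevent the boundary measure from living on the exceptional set.
Accordingly, for $p\le m$, the rectifiability theorem of~\cite{DeM21} covers
only points at which the boundary measure is assumed to have finite upper
density. For general varifolds we are not aware of an earlier proof even that
$\|\delta V\|$ vanishes on sets of dimension less than $m-1$.

The usual proof for $m=n$ slices the density into level sets, and a varifold
admits no such decomposition. We start instead from the monotonicity
identity~\eqref{eq:mono}. It says that the density ratio at $x$, plus a
non-negative \emph{excess} measuring how far $V$ is from being conical
about~$x$, equals a truncated $m-1$~dimensional Riesz transform of $\delta V$
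at~$x$. We integrate this identity in $x$ with respect to $\|\delta V\|$
itself. If the direction of $\delta V$ were constant, the result would be zero
because the kernel is odd. The direction is only measurable, so there remains
an error, which is the product of a small number and the $L^2$~norm of the
Riesz transform of the positive measure~$\|\delta V\|$.

The main point is that this norm is controlled by the excess, so the error can
be absorbed. In section~\ref{sec:inv} we show that, in a ball with small excess,
$\|\delta V\|$ is nearly invariant under translations along an
$m-1$~dimensional plane. It need not be \emph{close} to such a plane, as the
derivative of a function of one variable shows. Nevertheless, we prove in
section~\ref{sec:flat} that approximate invariance controls the
$\beta$~numbers of any measure after summation over all scales. A theorem of
Girela-Sarri\'on~\cite{Gir19}, which builds on the work of Azzam and
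Tolsa~\cite{AT15}, then bounds the Riesz transform. Since this theorem requires
the very density bound we wish to prove, the argument is run above a stopping
radius, constructed in section~\ref{sec:proof}.

Several devices come from the theory of singular integrals for non-doubling
measures. Truncating an odd kernel symmetrically at a Lipschitz radius is due
to Nazarov, Treil, and Volberg~\cite{NTV}. Lemma~\ref{lem:osc} is a form of
the Riesz system inequality of Jaye and Nazarov, and the passage to doubling
ancestors in section~\ref{sec:proof} resembles their upward domination;
see~\cite{JN16}. Our coefficients $\gamma$ are relatives of Tolsa's
$\alpha$~numbers~\cite{Tol09}. A different square function controlling the
$\beta$~numbers was studied by Jaye, Nazarov, and Tolsa~\cite{JNT18}.

\section{Notation}

Our notation is mostly that of~\cite{Fed69} and~\cite{All72}. Throughout,
\[
  2\le m\le n \quad\text{and}\quad s=m-1 .
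\]
The closed ball with centre $a$ and radius $r$ is $\B(a,r)$, and
$t\B(a,r)=\B(a,tr)$. For $T\in\G(n,k)$ the orthogonal projections onto $T$ and
$T^\perp$ are $\pr T$ and $\pp T$, and $\dv_TX=\pr T\bullet\uD X$. We shall use
that $\|\pr T-\pr P\|=\|\pp T\circ\pr P\|$ whenever $\dim T=\dim P$;
see~\cite[8.9(3)]{All72}. The derivative in direction $v$ is~$\partial_v$.

If $U\subseteq\R^n$ is open and $V\in\Var_m(U)$, then
$\delta V(X)=\int\dv_TX(y)\ud V(y,T)$. If $\|\delta V\|$ is a Radon measure, we
fix a Borel map $\eta$, with $|\eta|=1$ everywhere, such that
\[
  \delta V(X)=\int X\bullet\eta\ud\|\delta V\|
\]
for all compactly supported fields $X$ of class $\mathscr C^1$.

We write $a\lesssim b$ if $a\le Cb$, and $a=O(b)$ if $|a|\lesssim b$. Unless
stated otherwise, $C$ depends only on~$n$. For a ball $B$ of radius $r$ we let
$\mathcal T(B)$ be the set of all $\psi\in\mathscr C^3(\R^n,\R)$ with
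$\spt\psi\subseteq B$ and $r^j\|\uD^j\psi\|\le1$ for $j=0,1,2,3$.

The family of half-open dyadic cubes in $\R^n$ is $\mathcal D$. For
$Q\in\mathcal D$ with centre $c_Q$ and side length $l_Q$ we set
\[
  r_Q=3\sqrt n\,l_Q ,\qquad B_Q=\B(c_Q,r_Q).
\]
The cube in $\mathcal D$ of side length $2^jl_Q$ which contains $Q$ is $Q^j$.
Note that
\begin{equation}\label{eq:centres}
  |c_Q-c_{Q^j}|\le 2^jr_Q/6 .
\end{equation}

\section{Statement of the main result}

\begin{theorem}\label{thm:main}
Assume $U\subseteq\R^n$ is open, $V\in\Var_m(U)$, and $\|\delta V\|$ is a Radon
measure. Then
\begin{enumerate}
\item\label{i:ac} $\|\delta V\|(A)=0$ whenever $A\subseteq U$ and
$\HM^{m-1}(A)=0$.
\end{enumerate}
Moreover, for $\|\delta V\|$~almost all $x$ and all $R>0$ with
$\B(x,R)\subseteq U$,
\begin{enumerate}[resume]
\item\label{i:dens} $\dens^{*m}(\|V\|,x)<\infty$ and
$\dens^{*\,m-1}(\|\delta V\|,x)<\infty$;
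\item\label{i:exc} $\displaystyle\int_{0<|y-x|\le R}
\frac{|\pp T(y-x)|^2}{|y-x|^{m+2}}\ud V(y,T)<\infty$;
\item\label{i:riesz} $\displaystyle\sup_{0<r<R}\Bigl|\int_{r<|y-x|\le R}
\frac{y-x}{|y-x|^m}\ud\|\delta V\|(y)\Bigr|<\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
A flat disc shows that in~\ref{i:ac} one cannot replace $\HM^{m-1}$ by the
Hausdorff measure of any gauge function which is $o(r^{m-1})$. We exclude $m=1$
only because~\ref{i:ac} is then trivial.
\end{remark}

\begin{remark}
Finiteness of the density at $\|V\|$~almost all points is classical;
see~\cite[40.5]{Sim83}. By~\ref{i:dens}, varifold tangents exist also at almost
every point of the generalised boundary.
\end{remark}

\section{Approximate translation invariance}\label{sec:inv}

A varifold which is conical about several points has tangent planes containing
their differences. In the next lemma these points are sampled from
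$\|\delta V\|$. We first show that they spread in at least $s$ directions.
Then, according to whether or not they spread in an $m$-th direction, we test
the first variation with fields whose tangential divergence nearly vanishes.
It is essential that the final estimate is linear in~$E$.

\begin{lemma}\label{lem:inv}
Assume $V\in\Var_m(\R^n)$, $\nu=\|\delta V\|$ is a Radon measure,
$B=\B(0,1)$, $M=\nu(B)>0$, $\Delta\ge1$, $\Lambda>0$, $\omega\ge0$, $E\ge0$,
$e,e_0\in\R^n$, $|e|\le|e_0|=1$, and
\begin{gather*}
  \nu(2B)\le\Delta\,\nu(\tfrac14B),\qquad \|V\|(2B)\le\Lambda,\qquad
  \int_{2B}|\eta-e_0|\ud\nu\le\tfrac14M,\\
  \Bigl|\int X\bullet(\eta-e)\ud\nu\Bigr|\le\omega\Lip X
  \quad\text{for Lipschitz fields $X$ with $\spt X\subseteq2B$},\\
  E^2=\frac1M\int_B\int_{2B\times\G(n,m)}|\pp T(y-x)|^2\ud V(y,T)\ud\nu(x).
\end{gather*}
Then there exists $L\in\G(n,s)$ such that
\[
  \Bigl|\int\partial_v\psi\ud\nu\Bigr|\le C(n,\Delta)\,(\Lambda^{1/2}E+\omega)
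  \quad\text{for $v\in L$ with $|v|=1$ and $\psi\in\mathcal T(\tfrac12B)$}.
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $n$ and $\Delta$, integrals with respect
to $V$ are taken over $2B\times\G(n,m)$, and $\av F=\int_BF\ud\nu$. Dividing
$V$ by $\Lambda$, we assume $\Lambda=1$. Set $a=E+\omega$. For $X$ of class
$\mathscr C^1$ supported in $2B$ we have
\begin{equation}\label{eq:test}
  \Bigl|\int X\bullet e\ud\nu\Bigr|\le\int|\dv_TX|\ud V+a\Lip X .
\end{equation}
Since $|\int\partial_v\psi\ud\nu|\le M$ for every unit vector $v$, we may assume
\begin{equation}\label{eq:small}
  a\le\iota M ,
\end{equation}
where $\iota=\iota(n,\Delta)>0$ is as small as required below.

Fix a smooth function $\zeta$, supported in $2B$, with $0\le\zeta\le1$ and
$\zeta=1$ on~$B$. Then
$\delta V(\zeta e_0)\ge\int\zeta\ud\nu-M/4\ge\frac34\int\zeta\ud\nu$, and this
quantity differs from $(e\bullet e_0)\int\zeta\ud\nu$ by $O(a)$; hence,
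\begin{equation}\label{eq:M}
  M\lesssim\|V\|(2B)\le1\qquad\text{and}\qquad|e|\ge\tfrac12 .
\end{equation}
Fix also a smooth non-increasing $\chi:\R\to[0,1]$ with $\chi(t)=1$ for
$t\le1/16$ and $\chi(t)=0$ for $t\ge1/4$.

Let $\bar x$ be the barycentre of $\nu$ restricted to $B$. Let
$1\ge f_1^2\ge\dots\ge f_n^2$, with $f_i\ge0$, be the eigenvalues of the
quadratic form $v\mapsto M^{-1}\int_B((x-\bar x)\bullet v)^2\ud\nu(x)$, and let
$v_1,\dots,v_n$ be corresponding orthonormal eigenvectors. Expanding the square
in the definition of $E$ gives
\begin{equation}\label{eq:expand}
  \int\Bigl(|\pp T(y-\bar x)|^2+\sum_{i=1}^nf_i^2|\pp Tv_i|^2\Bigr)\ud V(y,T)
  =E^2\le a^2 .
\end{equation}

\emph{Step 1: $f_s\gtrsim1$.} Let $A$ be the set of those $x\in B$ for which
$\int|\pp T(y-x)|^2\ud V\le2E^2$; then $\nu(A)\ge M/2$. For $x\in A$ and
$0<\varrho\le1/4$ put $z=y-x$, $t=|z|^2$,
$u(t)=(\varrho^2+t)^{-s/2}\chi(t)$, and
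\[
  X(y)=(su+2tu')\,e-2u'\,(z\bullet e)\,z .
\]
Using $s+1=m$ one computes
\[
  \dv_TX=-(2mu'+4tu'')\,(\pp Tz\bullet e)+4u''\,|\pp Tz|^2\,(z\bullet e),
\]
so the right-hand side of~\eqref{eq:test} is at most $C(\varrho)a$. Since
$u'\le0$, we have $X\bullet e\ge(su+2tu')|e|^2$, and
\[
  su+2tu'=s\varrho^2(\varrho^2+t)^{-s/2-1}\chi(t)
  +2t(\varrho^2+t)^{-s/2}\chi'(t).
\]
The first summand is non-negative and is $\gtrsim\varrho^{-s}$ for
$t\le\varrho^2$. The second is bounded independently of $\varrho$. Therefore,
\[
  \varrho^{-s}\nu(\B(x,\varrho))\lesssim\nu(2B)+C(\varrho)a\lesssim M
  \quad\text{for $x\in A$},
\]
provided $\iota\,C(\varrho)\le1$. Let
$\Pi=\bar x+\lin\{v_1,\dots,v_{s-1}\}$. The points of $A$ within distance
$\varrho$ of $\Pi$ can be covered by $O(\varrho^{1-s})$ balls of radius
$\varrho$ centred in~$A$, so they have $\nu$~measure $O(\varrho M)$. We fix
$\varrho=\varrho(n,\Delta)$ so that this is at most $M/4$. Then
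\[
  nf_s^2\ge\sum_{i\ge s}f_i^2=M^{-1}\av{\dist(\cdot,\Pi)^2}\ge\varrho^2/4 .
\]

From now on $z=y-\bar x$ and $f=f_m$.

\emph{Step 2: the case $Mf^2\le a$.} Set $S=\lin\{v_1,\dots,v_s\}$,
$z'=\pr Sz$, $z''=\pp Sz$, and $d(y,T)=|\pp Tz|+\sum_{i\le s}|\pp Tv_i|$. By
\eqref{eq:expand}, \eqref{eq:M}, and Step~1,
\begin{equation}\label{eq:thin}
  \int d\ud V\lesssim a,\qquad \av{|z''|^2}\lesssim Mf^2\le a,\qquad
  \av{|z''|}\lesssim Mf .
\end{equation}
Let $v\in S$ and $w,\tilde w\in S^\perp$ be unit vectors. Let $\Psi=\Psi(z')$
be a function with $\mathscr C^2$~norm $O(1)$ which vanishes unless
$\bar x+z'\in\frac12B$. With $\chi$ and $\chi'$ evaluated at $|z''|^2$, define
\begin{align*}
  X_1&=\chi\,\partial_v\Psi\,w-2\chi'\,(z''\bullet w)\,\Psi\,v,\\
  X_2&=\chi\,\partial_v\Psi\,z''-(\chi+2|z''|^2\chi')\,\Psi\,v,\\
  X_3&=\chi\,\partial_v\Psi\,\bigl((z''\bullet w)\tilde w-(z''\bullet\tilde w)w\bigr).
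\end{align*}
These fields are supported in $B$, and we claim that $\dv_TX_j=O(d)$. Indeed,
the gradient
\[
  p=\nabla(\chi\,\partial_v\Psi)=\chi\nabla\partial_v\Psi+2\chi'\,\partial_v\Psi\,z''
\]
satisfies $|\pp Tp|\lesssim d$. Thus
$p\bullet\pr Tb=2\chi'\,\partial_v\Psi\,(z''\bullet b)+O(d)$ for bounded
$b\in S^\perp$. Moreover, $\dv_T(Fv)=\partial_vF+O(d)$ for functions $F$ with
bounded gradient, $\dv_Tz''=1+\sum_{i\le s}|\pp Tv_i|^2=1+O(d)$, and the last
factor of $X_3$ has antisymmetric derivative. The main terms cancel in each of
the three cases, which proves the claim.

We apply~\eqref{eq:test} to $X_1$, $X_2$, $X_3$. By~\eqref{eq:thin}, replacing
$\chi$ by $1$ and $\chi'$ by $0$ changes the integrals over $B$ by $O(a)$;
hence,
\begin{gather}
  (e\bullet w)\av{\partial_v\Psi}=O(a),\label{eq:X1}\\
  \av{(z''\bullet e)\,\partial_v\Psi}-(e\bullet v)\av\Psi=O(a),\label{eq:X2}\\
  (e\bullet\tilde w)\av{(z''\bullet w)\,\partial_v\Psi}
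  -(e\bullet w)\av{(z''\bullet\tilde w)\,\partial_v\Psi}=O(a).\label{eq:X3}
\end{gather}
Take first $\Psi(z')=\psi_0(\bar x+z')$, where $\psi_0\ge0$ is a fixed smooth
function supported in $\frac12B$ and equal to $1$ on $\frac38B$. Then
$\av\Psi\ge\nu(\frac14B)-64\av{|z''|^2}\gtrsim M$ by~\eqref{eq:small}
and~\eqref{eq:thin}, so~\eqref{eq:X2} yields
\[
  |\pr Se|\lesssim f+a/M\lesssim\iota^{1/2}.
\]
In particular $e''=\pp Se$ satisfies $|e''|\ge1/4$. Define the linear map
$\xi:S\to S^\perp$ by
\[
  \xi(v)=(e\bullet v)\,|e''|^{-2}e'' ;\qquad\text{then }\|\xi\|\lesssim f+a/M .
\]
We return to a general $\Psi$. Taking $w=e''/|e''|$ in~\eqref{eq:X1} gives the
first of the estimates
\begin{equation}\label{eq:moments}
  \av{\partial_v\Psi}=O(a),\qquad
  \av{(z''\bullet w)\,\partial_v\Psi}=(\xi(v)\bullet w)\av\Psi+O(a).
\end{equation}
The second follows from~\eqref{eq:X2} if $w$ is parallel to $e''$, from
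\eqref{eq:X3} with $\tilde w=e''/|e''|$ if $w\perp e''$, and by linearity for
all unit vectors $w\in S^\perp$.

Let $\psi\in\mathcal T(\frac12B)$ and set $\Psi_0(z')=\psi(\bar x+z')$ and
$\Psi_i(z')=\partial_{v_i}\psi(\bar x+z')$ for $i>s$. Taylor's formula gives
\begin{align*}
  \partial_v\psi&=\partial_v\Psi_0+\sum_{i>s}(z''\bullet v_i)\,\partial_v\Psi_i+O(|z''|^2),\\
  \partial_{\xi(v)}\psi&=\sum_{i>s}(\xi(v)\bullet v_i)\,\Psi_i+O(\|\xi\|\,|z''|).
\end{align*}
Subtracting and using~\eqref{eq:moments} and~\eqref{eq:thin}, we obtain
\[
  \bigl|\av{\partial_{v-\xi(v)}\psi}\bigr|\lesssim a+(f+a/M)Mf\lesssim a .
\]
Since $|v-\xi(v)|\ge|v|$, the plane $L=\{v-\xi(v):v\in S\}$ has the required
property.

\emph{Step 3: the case $Mf^2>a$.} Set $P=\lin\{v_1,\dots,v_m\}$ and
$q(y,T)=|\pp Tz|+\|\pr T-\pr P\|$. Then $|\pp Pz|\lesssim q$ and,
by~\eqref{eq:expand},
\begin{equation}\label{eq:thick}
  \int q^2\ud V\lesssim a^2/f^2\le Ma .
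\end{equation}
If $n>m$, then $\sum_{i\le m+1}|\pp Tv_i|^2\ge1$ for each $T\in\G(n,m)$, so
\eqref{eq:expand} and~\eqref{eq:M} give $Mf_{m+1}^2\lesssim a^2$. Hence, for
any $n\ge m$,
\begin{equation}\label{eq:height}
  \av{|\pp Pz|}\lesssim M^{1/2}a\lesssim a .
\end{equation}
Applying~\eqref{eq:test} to $\zeta\pp Pe$ and using~\eqref{eq:thick} we find
$M|\pp Pe|\lesssim(Ma)^{1/2}+a\lesssim\iota^{1/2}M$. Thus $w=\pr Pe$ satisfies
$|w|\ge1/4$. We set $L=\{v\in P:v\bullet w=0\}$.

Let $v\in L$ be a unit vector, $\psi\in\mathcal T(\frac12B)$, and
\[
  \Psi(y)=\psi(\bar x+\pr Pz),\qquad Y=\partial_v\Psi\,w-\partial_w\Psi\,v,\qquad
  X=\chi(|\pp Pz|^2)\,Y .
\]
The map $\uD Y=\pr P\circ\uD Y\circ\pr P$ has trace zero, so
$\dv_TY=-(\pr P\circ\pp T\circ\pr P)\bullet\uD Y=O(q^2)$. Differentiating the
cut-off produces $2\chi'\,\pp Pz\bullet(\pr T-\pr P)Y=O(q^2)$. Since $X$ is
supported in $B$ and $X\bullet e=|w|^2\chi\,\partial_v\Psi$, it follows from
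\eqref{eq:test} and~\eqref{eq:thick} that $\av{\chi\,\partial_v\Psi}=O(a)$.
Finally, $|\chi\,\partial_v\Psi-\partial_v\psi|\lesssim|\pp Pz|$,
so~\eqref{eq:height} completes the proof.
\end{proof}

\section{Flatness of approximately invariant measures}\label{sec:flat}

This section and the next one do not involve varifolds. The density ratios of a
measure which is invariant along an $s$~dimensional plane increase with the
radius, and they increase strictly whenever the measure is not flat. In
\ref{lem:beta} we prove an integrated form of this observation with quadratic
errors.

\begin{definition}
For a Radon measure $\nu$ over $\R^n$, $Q\in\mathcal D$, $x\in\R^n$, and $r>0$
we set
\begin{gather*}
  \gamma(\nu,Q)=\min_{L\in\G(n,s)}\ \sup\Bigl\{r_Q^{1-s}\Bigl|\int\partial_v\psi\ud\nu\Bigr|
  : v\in L,\ |v|=1,\ \psi\in\mathcal T(B_Q)\Bigr\},\\
  \beta(\nu,x,r)^2=\inf_\Pi\ r^{-s-2}\int_{\B(x,r)}\dist(y,\Pi)^2\ud\nu(y),\\
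  \mathcal J(\nu)=\int\int_0^\infty\beta(\nu,x,r)^2\,\frac{\nu(\B(x,r))}{r^s}\,\frac{\ud r}r\ud\nu(x),
\end{gather*}
where $\Pi$ runs over the $s$~dimensional affine planes. Note that
$\gamma(\nu,Q)\le r_Q^{-s}\nu(B_Q)$.
\end{definition}

\begin{lemma}\label{lem:beta}
If $\nu$ is a Radon measure over $\R^n$ with compact support, then
\[
  \mathcal J(\nu)\lesssim\sum_{Q\in\mathcal D}\gamma(\nu,Q)^2\,\nu(B_Q).
\]
\end{lemma}

\begin{proof}
Write $\gamma_Q=\gamma(\nu,Q)$ and let $L_Q$ be a minimising plane. Put
$\varphi(t)=\max\{1-t,0\}^{10}$, so that $\varphi\le|\varphi'|$ on
$[0,\infty)$. For $r>0$ and $L\in\G(n,s)$ define
\[
  u_r(x)=\frac1{r^s}\int\varphi\ud\nu(y),\quad
  w(x)=\frac1{r^s}\int\varphi\,z\ud\nu(y),\quad
  h_L(x)=\frac2{r^{s+2}}\int|\varphi'|\,|\pp Lz|^2\ud\nu(y),
\]
where $z=y-x$ and $\varphi$, $\varphi'$ are evaluated at $|z|^2/r^2$. We
abbreviate $u=u_r$. Differentiation under the integral shows that, for every
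$L$,
\begin{equation}\label{eq:du}
  r\,\partial_ru=\dv_Lw+h_L .
\end{equation}

Fix $r$ and consider the cubes $Q$ of the generation for which $l_Q\le r<2l_Q$.
Let $\{\chi_Q\}$ be a smooth partition of unity with
$\spt\chi_Q\subseteq\B(c_Q,\sqrt n\,l_Q)$ and $\|\uD^j\chi_Q\|\lesssim r^{-j}$
for $j\le3$. If $x\in\spt\chi_Q$, then $\B(x,r)\subseteq B_Q$. As a function of
$y$, the field $\varphi z$ is the gradient of
$-\frac1{22}r^2\max\{1-|z|^2/r^2,0\}^{11}$. Hence, setting
$w_Q=\pr{(L_Q)}w$, we have on $\spt\chi_Q$ and for $j\le3$
\begin{equation}\label{eq:wQ}
  \|\uD^jw_Q\|\lesssim r^{1-j}\gamma_Q,\qquad
  |\pr{(L_Q)}\nabla u|\lesssim r^{-1}\gamma_Q,\qquad
  \|\uD^ju\|\lesssim r^{-s-j}\nu(B_Q).
\end{equation}
We write
\[
  \chi_Q\,u\dv_{L_Q}w=\dv_{L_Q}(\chi_Quw_Q)-\chi_Q\nabla u\bullet w_Q-u\nabla\chi_Q\bullet w_Q .
\]
The components of $\chi_Quw_Q$ are multiples of elements of $\mathcal T(B_Q)$
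with factor $O(r^{1-s}\gamma_Q\nu(B_Q))$. So, by the definition of $\gamma_Q$,
the $\nu$~integral of the first term on the right is
$O(\gamma_Q^2\nu(B_Q))$. The same is true of the second term by~\eqref{eq:wQ}.

We estimate the third term pointwise. Given $x$, consider the boundedly many
cubes $Q$ with $x\in\spt\chi_Q$. Let $g(x)$ be the largest of their numbers
$\gamma_Q$, let $Q_0$ be one of them for which $h_{L_Q}(x)$ is least, and set
$S=L_{Q_0}$ and $h(x)=h_S(x)$. We claim that for each of these cubes, at $x$,
\begin{equation}\label{eq:claim}
  u\,|w_Q-w_{Q_0}|\lesssim r\,g\,\bigl(g+(uh)^{1/2}\bigr).
\end{equation}
If $u\le2h$, this follows from~\eqref{eq:wQ}. Assume $u>2h$ and
$\tau=\|\pr{(L_Q)}-\pr S\|>0$. Choose a unit vector $v\in L_Q$ with
$|\pp Sv|=\tau$, and set $\xi=\pp Sv/\tau$ and
$\psi(y)=\varphi\,(z\bullet\xi)/r$. Then
\[
  r^{1-s}\int\partial_\xi\psi\ud\nu
  =u-\frac2{r^{s+2}}\int|\varphi'|\,(z\bullet\xi)^2\ud\nu\ge u-h\ge\frac u2 .
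\]
Since $\tau\xi=v-\pr Sv$ and $\spt\psi\subseteq B_Q\cap B_{Q_0}$, we get
$\tau u\lesssim g$. On the other hand
$|w|\le|w_{Q_0}|+|\pp Sw|\lesssim rg+r(uh)^{1/2}$ by the Cauchy--Schwarz
inequality. As $|w_Q-w_{Q_0}|\le\tau|w|$, the claim follows.

Because $\sum_Q\nabla\chi_Q=0$, \eqref{eq:claim} implies
\[
  \Bigl|\sum_Qu\nabla\chi_Q\bullet w_Q\Bigr|\le\tfrac12uh+Cg^2 .
\]
We multiply~\eqref{eq:du}, taken with $L=L_Q$, by $\chi_Qu$, sum over $Q$, and
integrate. This gives
\[
  \frac r2\,\frac{\mathrm d}{\mathrm dr}\int u_r^2\ud\nu
  \ge\frac12\int u\min_Lh_L\ud\nu-C\sum_{l_Q\le r<2l_Q}\gamma_Q^2\,\nu(B_Q).
\]
Now $u(x)\min_Lh_L(x)\gtrsim r^{-s}\nu(\B(x,r/2))\,\beta(\nu,x,r/2)^2$.
Integrating with respect to $\mathrm dr/r$ over $(t,1/t)$, the left-hand side
contributes at most $\frac12t^{2s}\nu(\R^n)^3$. We conclude by letting
$t\downarrow0$.
\end{proof}

\section{Truncated Riesz transforms}\label{sec:riesz}

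We recall the one deep result on which we rely, and then adapt it to measures
whose density ratios are bounded only above a variable radius.

\begin{theorem}[{\cite[Main Lemma]{Gir19}}]\label{thm:GS}
If $\nu$ is a Radon measure over $\R^n$ with compact support and
$\nu(\B(x,r))\le\lambda r^s$ for all $x\in\R^n$ and $r>0$, then
\[
  \int\sup_{r>0}\Bigl|\int_{|y-x|>r}\frac{y-x}{|y-x|^{s+1}}\ud\nu(y)\Bigr|^2\ud\nu(x)
  \lesssim\lambda^2\nu(\R^n)+\mathcal J(\nu).
\]
\end{theorem}

The dependence on $\lambda$ is obtained by applying the cited result to
$\nu/\lambda$.

\begin{setting}\label{set:rho}
Assume $\nu$ is a probability measure over $\R^n$ with compact support,
$\lambda>0$, $\rho:\R^n\to(0,\infty)$, $\Lip\rho\le1/10$, and
\[
  \nu(\B(x,r))\le\lambda r^s\quad\text{whenever $x\in\R^n$ and $r\ge\rho(x)$}.
\]
We denote the norm of $L^2(\nu)$ by $\|\cdot\|_2$ and set
\begin{gather*}
  \mathcal Q=\{Q\in\mathcal D:r_Q\ge\rho(c_Q)\},\qquad
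  K_r(z)=\frac z{\max\{|z|,r\}^m},\\
  R_\rho f(x)=\sup_{r\ge\rho(x)}\Bigl|\int K_r(y-x)f(y)\ud\nu(y)\Bigr| .
\end{gather*}
By~\eqref{eq:centres}, $Q\in\mathcal Q$ implies $Q^j\in\mathcal Q$ for all $j$.
\end{setting}

\begin{lemma}\label{lem:osc}
Assume~\ref{set:rho} and let $f$ be a Borel map into $\R$ or $\R^n$ with
$|f|\le1$. Then for $Q\in\mathcal Q$ there exist constants $f_Q$ and
$\omega_Q\ge0$ such that $|f_Q|\le1$,
\begin{gather*}
  \Bigl|\int X\bullet(f-f_Q)\ud\nu\Bigr|\le\omega_Q\,r_Q^{s+1}\Lip X
  \quad\text{for Lipschitz $X$ with $\spt X\subseteq2B_Q$},\\
  \text{and}\qquad\sum_{Q\in\mathcal Q}\omega_Q^2\,r_Q^s\lesssim\lambda .
\end{gather*}
\end{lemma}

\begin{proof}
There are $3^n$ dyadic lattices such that each ball $2B_Q$ lies in a cube $Q^*$
of one of them with $l_{Q^*}\lesssim r_Q$; see~\cite[Lemma~2.5]{HLP13}. Let
$f_Q$ be the $\nu$~mean of $f$ over $Q^*$, or zero if $\nu(Q^*)=0$. On $Q^*$ we
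have $f-f_Q=\sum_Pd_P$ in $L^2(\nu)$, where $P$ runs over the subcubes of $Q^*$
in that lattice and $d_P$ is the martingale difference of $f$ associated
with~$P$. Since $d_P$ vanishes outside $P$ and has integral zero, the first
assertion holds with
\[
  \omega_Q=\sqrt n\,r_Q^{-s}\sum_{P\subseteq Q^*}\frac{l_P}{r_Q}\,\nu(P)^{1/2}\|d_P\|_2 .
\]
As $\sum_P(l_P/r_Q)\nu(P)\lesssim\nu(Q^*)\lesssim\lambda r_Q^s$, the
Cauchy--Schwarz inequality yields
\[
  \omega_Q^2\,r_Q^s\lesssim\lambda\sum_{P\subseteq Q^*}\frac{l_P}{r_Q}\,\|d_P\|_2^2 .
\]
A given $P$ lies in $Q^*$ for boundedly many $Q$ of each generation, and only
if $l_P\lesssim r_Q$. It remains to note that $\sum_P\|d_P\|_2^2\le1$ in each
lattice.
\end{proof}

\begin{lemma}\label{lem:riesz}
Assume~\ref{set:rho} and let $f:\R^n\to[-1,1]$ be a Borel function. Then
\[
  \|R_\rho f\|_2^2\lesssim\lambda^2+\Sigma,\qquad\text{where}\quad
  \Sigma=\sum_{Q\in\mathcal Q}\gamma(\nu,Q)^2\,\nu(B_Q).
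\]
\end{lemma}

\begin{proof}
Writing $f=3\cdot\frac{f+2}3-2$, we may assume $1/3\le f\le1$. Let $\pi_y$ be
the uniform probability measure on $\B(y,\rho(y))$ and set
$\tilde\nu=\int\pi_y\,f(y)\ud\nu(y)$. If $\B(y,\rho(y))$ meets $\B(x,r)$, then
$|x-y|\le3\max\{r,\rho(x)\}$, and in case $r\le\rho(x)$ also
$\rho(y)\ge\rho(x)/2$. Since $n-s\ge1$, it follows that
\begin{equation}\label{eq:growth}
  \tilde\nu(\B(x,r))\lesssim\lambda r^s\min\{1,r/\rho(x)\}
  \quad\text{for $x\in\R^n$ and $r>0$}.
\end{equation}

We claim that
\begin{equation}\label{eq:tilde}
  \sum_{Q\in\mathcal D}\gamma(\tilde\nu,Q)^2\,\tilde\nu(B_Q)\lesssim\lambda^2+\Sigma .
\end{equation}
If $Q\notin\mathcal Q$ and $x\in B_Q$, then $r_Q\lesssim\rho(x)$ and
$\gamma(\tilde\nu,Q)\lesssim\lambda r_Q/\rho(x)$ by~\eqref{eq:growth}. Summing
a geometric series for each $x$, we see that these cubes contribute
$O(\lambda^2)$. Let $Q\in\mathcal Q$. For $\psi\in\mathcal T(B_Q)$ and $|v|=1$
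we have $\Lip\partial_v\psi\le r_Q^{-2}$. Comparing $\tilde\nu$ with $f\nu$,
and then $f\nu$ with $f_Q\nu$ by means of~\ref{lem:osc}, we get
\[
  \gamma(\tilde\nu,Q)\le\gamma(\nu,Q)+\omega_Q+r_Q^{-s-1}\int_{3B_Q}\rho\ud\nu,
  \qquad\tilde\nu(B_Q)\le\nu(3B_Q)\lesssim\lambda r_Q^s .
\]
By~\eqref{eq:centres}, $3B_Q\subseteq B_{Q^2}$ and so
$\gamma(\nu,Q)\lesssim\gamma(\nu,Q^2)$. Therefore,
\[
  \gamma(\tilde\nu,Q)^2\,\tilde\nu(B_Q)\lesssim\gamma(\nu,Q^2)^2\,\nu(B_{Q^2})
  +\lambda\,\omega_Q^2\,r_Q^s+\lambda^2\int_{3B_Q}(\rho/r_Q)^2\ud\nu .
\]
Since $\rho\le2r_Q$ on $3B_Q$, summation over $\mathcal Q$
proves~\eqref{eq:tilde}.

Set $F(x')=\sup_{r>0}|\int K_r(y'-x')\ud\tilde\nu(y')|$. By~\eqref{eq:growth},
$F$ differs by $O(\lambda)$ from the maximal function appearing
in~\ref{thm:GS}. Hence~\ref{thm:GS}, \ref{lem:beta}, and~\eqref{eq:tilde} give
\begin{equation}\label{eq:F}
  \int F^2\ud\tilde\nu\lesssim\lambda^2+\Sigma .
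\end{equation}
Suppose $x'\in\B(x,\rho(x))$, $y'\in\B(y,\rho(y))$, and $r\ge\rho(x)$. Using
$\|\uD K_r(z)\|\lesssim\max\{|z|,r\}^{-m}$, and treating the cases
$|x-y|\le10\rho(x)$ and $|x-y|>10\rho(x)$ separately, we find
\[
  |K_r(y-x)-K_r(y'-x')|\lesssim\frac{\rho(x)}{(|x-y|+\rho(x))^m}
  +\frac{\rho(y)}{(|x-y|+\rho(y))^m}.
\]
The integral of the first summand with respect to $\mathrm d\nu(y)$ is
$O(\lambda)$. Denote the integral of the second by $H(x)$. Then
\begin{equation}\label{eq:compare}
  R_\rho f(x)\lesssim F(x')+\lambda+H(x)\quad\text{for $x'\in\B(x,\rho(x))$}.
\end{equation}
For $g\ge0$, Fubini's theorem and a decomposition into dyadic annuli about $y$
show that $\int Hg\ud\nu\lesssim\lambda\int M_\nu g\ud\nu$, where $M_\nu$ is the
centred maximal operator of $\nu$. This operator is bounded on $L^2(\nu)$
(see~\cite[2.19]{Mat95}), so $\|H\|_2\lesssim\lambda$. We
square~\eqref{eq:compare}, integrate with respect to
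$\mathrm d\pi_x(x')\,f(x)\ud\nu(x)$, and use~\eqref{eq:F}.
\end{proof}

\section{Averaging the monotonicity identity}\label{sec:mono}

Let $V\in\Var_m(\R^n)$ have compact support and let $\nu=\|\delta V\|$ be
finite. The monotonicity identity (cf.~\cite[\S17]{Sim83}) states that for
$x\in\R^n$ and $r>0$
\begin{equation}\label{eq:mono}
  \frac{\|V\|(\B(x,r))}{r^m}
  +\int_{|y-x|>r}\frac{|\pp T(y-x)|^2}{|y-x|^{m+2}}\ud V(y,T)
  =\frac1m\int K_r(y-x)\bullet\eta(y)\ud\nu(y).
\end{equation}
For radii whose sphere has $\|V\|$~measure zero it follows by testing with
mollifications of $K_r(\cdot-x)$, and both sides are right continuous in~$r$.

We now put $r=\rho(x)$ and integrate in $x$. The dependence of the radius on
$x$ spoils the antisymmetry of the kernel, but if $\Lip\rho$ is small, then the
defect can be absorbed.

\begin{lemma}\label{lem:avg}
There exists $\kappa=\kappa(n)\in(0,1/10]$ with the following property. Assume
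$V\in\Var_m(\R^n)$ has compact support, $\nu=\|\delta V\|$, $\lambda$, $\rho$
satisfy~\ref{set:rho}, $\varepsilon,r_1>0$, $e:\R^n\to\B(0,1)$, and
\[
  \Lip\rho\le\kappa,\quad\rho\le r_1,\quad r_1^{-s}\le\lambda,\quad
  r_1\Lip e\le\varepsilon,\quad\|\eta-e\|_2\le\varepsilon .
\]
Let $\mathcal E$ be the integral with respect to $\mathrm d\nu(x)$ of the
left-hand side of~\eqref{eq:mono} with $r=\rho(x)$, and let
\[
  I=\int\rho(x)^{-s}\,\nu(\B(x,\rho(x)))\ud\nu(x).
\]
Then $\mathcal E+I\lesssim\varepsilon\,(\lambda+\|R_\rho1\|_2)$.
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $\kappa$. All integrals are finite
because $\rho$ has a positive minimum on $\spt\nu$. Set $g=\eta-e$ and
\[
  k(x,y)=K_{\min\{\rho(x),\rho(y)\}}(y-x)=-k(y,x).
\]
The difference $k(x,y)-K_{\rho(x)}(y-x)$ vanishes for $|x-y|\ge\rho(x)$ and is
$O(\kappa\rho(x)^{-s})$ otherwise. Hence, by~\eqref{eq:mono} and antisymmetry,
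\[
  m\mathcal E\le C\kappa I
  +\frac12\iint k(x,y)\bullet(e(y)-e(x))\ud\nu(y)\ud\nu(x)
  -\int g(y)\bullet\int k(y,x)\ud\nu(x)\ud\nu(y).
\]
The last term is at most $\varepsilon(\|R_\rho1\|_2+C\lambda)$. Splitting
$\B(x,r_1)$ into dyadic annuli and using
$|k(x,y)|\lesssim\max\{|x-y|,\rho(x)\}^{-s}$, we get
\[
  \int|k(x,y)|\,|x-y|\ud\nu(y)\lesssim\lambda r_1+r_1^{1-s}\lesssim\lambda r_1 ,
\]
so the middle term is $O(\varepsilon\lambda)$. Thus,
\begin{equation}\label{eq:E}
  \mathcal E\lesssim\kappa I+\varepsilon\,(\lambda+\|R_\rho1\|_2).
\end{equation}

Next, we bound $I$ in terms of $\mathcal E$. For fixed $x$ we test the first
variation with $\zeta\,e(x)$, where $0\le\zeta\le1$, $\zeta=1$ on
$\B(x,\rho(x)/2)$, $\spt\zeta\subseteq\B(x,\rho(x))$, and
$|\nabla\zeta|\lesssim1/\rho(x)$. On the support of $\zeta$ we have
$\eta\bullet e(x)\ge1-|g|-\varepsilon$; hence,
\[
  \nu(\B(x,\rho(x)/2))\lesssim\frac{\|V\|(\B(x,\rho(x)))}{\rho(x)}
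  +\int_{\B(x,\rho(x))}(|g|+\varepsilon)\ud\nu .
\]
We divide by $\rho(x)^s$ and integrate. As $\rho(x)$ and $\rho(y)$ are
comparable for $|x-y|\le\rho(x)$, Fubini's theorem gives
\begin{equation}\label{eq:Iprime}
  I'=\int\rho(x)^{-s}\,\nu(\B(x,\rho(x)/2))\ud\nu(x)\lesssim\mathcal E+\varepsilon\lambda .
\end{equation}
Choose a maximal disjointed family of balls $\B(p_i,\rho(p_i)/20)$. The balls
$\B(p_i,\rho(p_i)/8)$ cover $\R^n$, so there is a Borel partition of $\R^n$
into sets $A_i\subseteq\B(p_i,\rho(p_i)/8)$. If $x\in A_i$, then
$A_i\subseteq\B(x,\rho(x)/2)$; hence,
$I'\gtrsim\sum_i\rho(p_i)^{-s}\nu(A_i)^2$. If $x\in A_i$, $y\in A_j$, and
$|x-y|\le\rho(x)$, then $|p_i-p_j|\le2\rho(p_i)$. For such pairs $(i,j)$ the
radii $\rho(p_i)$ and $\rho(p_j)$ are comparable, and every index occurs in
boundedly many pairs. Using $\nu(A_i)\nu(A_j)\le\nu(A_i)^2+\nu(A_j)^2$ we
obtain $I\lesssim I'$. Together with~\eqref{eq:E} and~\eqref{eq:Iprime} this
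proves the lemma for small enough~$\kappa$.
\end{proof}

\section{Finiteness of the density}\label{sec:proof}

In this section we prove~\ref{thm:main}. We stop at the balls in which
$\|\delta V\|$ is too large, or $\|V\|$ is too large, or $\eta$ is far from
constant. Above the resulting radius $\rho$, lemmas~\ref{lem:inv}
and~\ref{lem:riesz} bound the Riesz transform by $\mathcal E$,
while~\ref{lem:avg} bounds $\mathcal E$ by a small multiple of the Riesz
transform. The two estimates together show that the stopping balls cover only a
small part of $\|\delta V\|$.

\begin{proof}[Proof of~\ref{thm:main}]
Item~\ref{i:ac} follows from~\ref{i:dens} by~\cite[2.10.19(1)]{Fed69}, and the
other items are local. Multiplying $V$ by a smooth cut-off function keeps
$\|\delta V\|$ Radon and changes nothing on the interior of the set where the
cut-off equals one. After normalising, we may therefore assume that $U=\R^n$,
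that $V$ has compact support, and that $\nu=\|\delta V\|$ is a probability
measure. For $r_0>0$ define
\[
  \Phi_{r_0}(x)=\sup_{r\ge r_0}\Bigl(\frac{\nu(\B(x,r))}{r^s}
  +\Bigl|\int K_r(y-x)\ud\nu(y)\Bigr|
  +\int K_r(y-x)\bullet\eta(y)\ud\nu(y)\Bigr).
\]
In view of~\eqref{eq:mono}, it suffices to show that
$\lim_{r_0\downarrow0}\Phi_{r_0}$ is finite $\nu$~almost everywhere.

\emph{Step 1: the stopping radius.} Let $\kappa$ be as in~\ref{lem:avg}. Fix an
integer $J=J(n)$ with $2^J\ge72/\kappa$ and set $\Delta=2^{(n+2s+5)J}$. Let
$0<\varepsilon<1$ and choose a Lipschitz map $e:\R^n\to\B(0,1)$ with
$\|\eta-e\|_2\le\varepsilon$. By the differentiation
theorem~\cite[2.8.18, 2.9.9]{Fed69} there exists $r_1>0$ such that
$r_1\Lip e\le\varepsilon$ and $\nu(N)\le\varepsilon$, where $N$ is the set of
those $x$ for which
\[
  \int_{\B(x,r)}|\eta-\eta(x)|\ud\nu>\frac{\nu(\B(x,r))}{4\Delta}
  \quad\text{for some $0<r\le2r_1/\kappa$}.
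\]
Set
\[
  \lambda=\max\bigl\{r_1^{-s},\,r_1^{-m}\|V\|(\R^n)\bigr\},\qquad
  \Lambda=\lambda/\varepsilon .
\]
Let $0<r_0<r_1$. No constant below depends on $\varepsilon$ or $r_0$. Let
$\mathcal S$ be the set of pairs $(a,r)\in\R^n\times[r_0,r_1]$ which satisfy at
least one of the conditions
\begin{align}
  &\nu(\B(a,r))>\lambda r^s,\tag{S1}\label{S1}\\
  &\|V\|(\B(a,r))>\Lambda r^m,\tag{S2}\label{S2}\\
  &\min_{|e_0|=1}\int_{\B(a,r)}|\eta-e_0|\ud\nu>\frac{\nu(\B(a,3r/\kappa))}{4\Delta},\tag{S3}\label{S3}
\end{align}
and define
\[
  \rho(x)=\sup\bigl(\{r_0\}\cup\{r-\kappa|x-a|:(a,r)\in\mathcal S\}\bigr).
\]
Then $\Lip\rho\le\kappa$, $r_0\le\rho\le r_1$, and $(x,r)\notin\mathcal S$
whenever $r>\rho(x)$. By the choice of $\lambda$, conditions~\eqref{S1}
and~\eqref{S2} fail for $r\ge r_1$. Since $\nu(\B(x,r))$ is right continuous in
$r$, the hypotheses of~\ref{set:rho} and~\ref{lem:avg} are satisfied. We use
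the notation $\mathcal Q$, $\Sigma$, $\mathcal E$, $I$ of~\ref{set:rho},
\ref{lem:riesz}, and~\ref{lem:avg}.

\emph{Step 2: $\Sigma\lesssim\lambda^2+\Lambda\mathcal E$.} Call
$P\in\mathcal Q$ \emph{doubling} if
\[
  0<\nu(6\kappa^{-1}B_P)\le\Delta\,\nu(\tfrac14B_P).
\]
Let $\alpha_P$ be defined like $\gamma(\nu,P)$, but with
$\mathcal T(\frac12B_P)$ in place of $\mathcal T(B_P)$.
Apply~\ref{lem:osc} to $\eta$ to obtain $\eta_P$ and $\omega_P$.

Suppose $P$ is doubling and $2r_P\le r_1$. Then $(c_P,2r_P)$ satisfies neither
\eqref{S2} nor~\eqref{S3}. Thus $\|V\|(2B_P)\le2^m\Lambda r_P^m$, and
$\int_{2B_P}|\eta-e_0|\ud\nu\le\nu(B_P)/4$ for some unit vector $e_0$. We
rescale $B_P$ to the unit ball and employ~\ref{lem:inv}, with $2^m\Lambda$,
$\eta_P$, $\omega_P$ in place of $\Lambda$, $e$, $\omega$, to get
\[
  \alpha_P^2\,\nu(B_P)\lesssim\frac\Lambda{r_P^{m+2}}
  \int_{B_P}\int_{2B_P\times\G(n,m)}|\pp T(y-x)|^2\ud V(y,T)\ud\nu(x)
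  +\lambda\,\omega_P^2\,r_P^s .
\]
If $x\in B_P$ and $y\in2B_P$, then $r_P\gtrsim\max\{|x-y|,\rho(x)\}$. So the
sum of the first terms over all such $P$ is at most a constant times
\[
  \Lambda\iint\frac{|\pp T(y-x)|^2}{\max\{|x-y|,\rho(x)\}^{m+2}}\ud V(y,T)\ud\nu(x)
  \le\Lambda\mathcal E .
\]
The second terms add up to $O(\lambda^2)$ by~\ref{lem:osc}. For cubes with
$2r_P>r_1$ we use $\alpha_P\lesssim r_P^{-s}$; they contribute
$O(r_1^{-2s})=O(\lambda^2)$. Altogether,
\begin{equation}\label{eq:doubling}
  \sum_{P\text{ doubling}}\alpha_P^2\,\nu(B_P)\lesssim\lambda^2+\Lambda\mathcal E .
\end{equation}

By~\eqref{eq:centres} and the choice of $J$, we have
$6\kappa^{-1}B_Q\subseteq\frac14B_{Q^J}$ for every $Q\in\mathcal D$. Let
$Q\in\mathcal Q$ with $\nu(B_Q)>0$. Let $i\ge1$ be the least integer for which
$P=Q^{iJ}$ is doubling; it exists because $\frac14B_{Q^j}$ contains $\spt\nu$
for large $j$. Then $B_Q\subseteq\frac14B_P$, and the minimality of $i$ gives
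\[
  \nu(B_Q)\le\nu(\tfrac14B_{Q^J})\le\Delta^{1-i}\,\nu(B_P).
\]
If $\psi\in\mathcal T(B_Q)$, then $2^{-3iJ}\psi\in\mathcal T(\frac12B_P)$;
hence, $\gamma(\nu,Q)\le2^{(s+2)iJ}\alpha_P$. At most $2^{niJ}$ cubes $Q$ lead
to the same pair $(P,i)$, so
\[
  \Sigma\le\sum_{P\text{ doubling}}\alpha_P^2\,\nu(B_P)
  \sum_{i\ge1}2^{(n+2s+4)iJ}\Delta^{1-i}.
\]
The inner series converges by the choice of $\Delta$, and~\eqref{eq:doubling}
finishes this step.

\emph{Step 3: absorption.} Combining~\ref{lem:riesz}, Step~2,
and~\ref{lem:avg}, and recalling $\varepsilon\Lambda=\lambda$, we obtain for
every Borel function $f$ with $|f|\le1$
\[
  \|R_\rho f\|_2^2\lesssim\lambda^2+\Lambda\mathcal E
  \lesssim\lambda^2+\lambda\|R_\rho1\|_2 .
\]
Since $R_\rho1\le r_0^{-s}$, the choice $f=1$ yields
$\|R_\rho1\|_2\lesssim\lambda$. Let $\eta_1,\dots,\eta_n$ be the components of
$\eta$ and set $Z=R_\rho1+\sum_jR_\rho\eta_j$. Using the last display
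and~\ref{lem:avg} once more, we conclude that
\begin{equation}\label{eq:final}
  \|Z\|_2\lesssim\lambda\qquad\text{and}\qquad I\lesssim\varepsilon\lambda .
\end{equation}

\emph{Step 4: $\nu(\{\rho>r_0\})\lesssim\varepsilon$.} For each $x$ with
$\rho(x)>r_0$ select $(a,r)\in\mathcal S$ such that
$r-\kappa|x-a|\ge\rho(x)-r_0$. Then
\[
  |x-a|\le r/\kappa,\qquad\rho(x)\le2r,\qquad r\le\rho(a)\le2r,
\]
and $\B(a,r)\subseteq\B(x,2r/\kappa)\subseteq\B(a,3r/\kappa)$.

If the selected pair satisfies~\eqref{S3}, these inclusions show that $x\in N$.
If it satisfies~\eqref{S2}, then~\eqref{eq:mono}, applied at $x$ with radius
$2r/\kappa\ge\rho(x)$, shows that $Z(x)\ge(\kappa/2)^m\Lambda$.
By~\eqref{eq:final}, such points have $\nu$~measure $O(\varepsilon^2)$.

Consider the selected pairs which satisfy~\eqref{S1}. Each of the balls
$\B(a,r)$ contains a Borel set $A$ of diameter at most $r/2$ with
$\nu(A)\gtrsim\lambda r^s$. For $y\in A$ we have $r/2\le\rho(y)\le3r$ and so
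$A\subseteq\B(y,\rho(y))$. Hence,
\[
  \int_{\B(a,r)}\rho(y)^{-s}\,\nu(\B(y,\rho(y)))\ud\nu(y)\gtrsim\lambda^2r^s .
\]
By the covering theorem~\cite[2.1]{Mat95} there are countably many of these
pairs $(a_i,r^{(i)})$ such that the balls $\B(a_i,r^{(i)}/\kappa)$ are disjoint
and their fivefold enlargements cover all the balls $\B(a,r/\kappa)$. Since
$5r^{(i)}/\kappa\ge\rho(a_i)$, the corresponding points $x$ have $\nu$~measure
at most
\[
  \sum_i\lambda\,(5r^{(i)}/\kappa)^s\lesssim I/\lambda\lesssim\varepsilon .
\]

\emph{Step 5: conclusion.} If $\rho(x)=r_0$, then
$\Phi_{r_0}(x)\le\lambda+Z(x)$. Therefore Step~4 and~\eqref{eq:final} give
\[
  \nu\bigl(\{\Phi_{r_0}>2\lambda/\varepsilon\}\bigr)\lesssim\varepsilon .
\]
The number $\lambda$ does not depend on $r_0$, and $\Phi_{r_0}$ increases as
$r_0\downarrow0$. Hence the set on which the limit is infinite has
$\nu$~measure $O(\varepsilon)$, and $\varepsilon$ was arbitrary.
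\end{proof}

\section{Applications: removable sets and free boundaries}\label{sec:appl}

The first application concerns the extension problem of~\cite{HL75}. For a
smooth surface with smooth boundary $E$, the quotient in~\eqref{eq:flux} is
controlled in the limit by the measure of the boundary, so the condition
expresses that the flux into $E$ is finite. No bound on the density ratios near
$E$ is assumed.

\begin{corollary}\label{cor:rem}
Assume $U\subseteq\R^n$ is open, $E\subseteq U$ is relatively closed, and
$\HM^{m-1}(E)=0$.
\begin{enumerate}
\item\label{i:rem1} If $V\in\Var_m(U)$ is stationary in $U\setminus E$ and
$\|\delta V\|$ is a Radon measure, then $V$ is stationary in~$U$.
\item\label{i:rem2} If $W\in\Var_m(U\setminus E)$ is stationary and, for each
compact set $K\subseteq U$,
\begin{equation}\label{eq:flux}
  \liminf_{r\downarrow0}\ r^{-1}\|W\|(\{x\in K:0<\dist(x,E)<r\})<\infty,
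\end{equation}
then the extension of $W$ by zero is a stationary varifold in $U$.
\end{enumerate}
\end{corollary}

\begin{proof}
In~\ref{i:rem1} the measure $\|\delta V\|$ is carried by $E$, so it vanishes by
\ref{thm:main}\ref{i:ac}. In~\ref{i:rem2} the extension $V$ has locally finite
mass by~\eqref{eq:flux}. Choose smooth functions $\zeta_r:\R^n\to[0,1]$ which
vanish near $E$, equal one where $\dist(\cdot,E)\ge r$, and satisfy
$|\nabla\zeta_r|\lesssim1/r$. For a smooth field $X$ supported in $K$ we have
$\delta W(\zeta_rX)=0$, so
\[
  \Bigl|\int\zeta_r\dv_TX\ud V\Bigr|
  \lesssim r^{-1}\|W\|(\{x\in K:0<\dist(x,E)<r\})\,\sup|X| .
\]
Letting $r\downarrow0$ along a sequence realising~\eqref{eq:flux}, we see that
$\|\delta V\|$ is a Radon measure, and~\ref{i:rem1} applies.
\end{proof}

\begin{remark}
Our method needs $\delta V$ to be a measure in order to approximate its
direction. It does not decide whether~\eqref{eq:flux} can be omitted.
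\end{remark}

Next, let $V$ be an $m$~dimensional varifold with free boundary in a compact
domain $\mathcal M\subseteq\R^n$ of class $\mathscr C^2$, with generalised mean
curvature $H\in L^1(\|V\|)$. De~Masi~\cite{DeM21} showed that
\[
  \delta V(X)=-\int X\bullet(H+\tilde H)\ud\|V\|+\int X\bullet\mathbf n\ud\sigma_V ,
\]
where $\tilde H$ is bounded, $\mathbf n$ is the outer unit normal of
$\mathcal M$, and $\sigma_V$ is a Radon measure on the boundary of
$\mathcal M$.

\begin{corollary}
The measure $\sigma_V$ vanishes on sets of $\HM^{m-1}$~measure zero and has
finite upper $m-1$~dimensional density $\sigma_V$~almost everywhere.
\end{corollary}

\begin{proof}
We have $\sigma_V\le\|\delta V\|+|H+\tilde H|\,\|V\|$. The first summand
vanishes on $\HM^{m-1}$~null sets by~\ref{thm:main}\ref{i:ac}. So does the
second, because $\|V\|$ has finite $m$~dimensional density $\|V\|$~almost
everywhere. The set where a Radon measure has infinite upper
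$m-1$~dimensional density is $\HM^{m-1}$~null by~\cite[2.10.19(3)]{Fed69}.
\end{proof}

\begin{remark}
Suppose that $V$ is also rectifiable, with density at least one
$\|V\|$~almost everywhere, and that $H\in L^p(\|V\|)$ for some $p>1$. The main
theorem of~\cite{DeM21} asserts that $\sigma_V$ is rectifiable on the set where
its lower $m-1$~dimensional density is positive and its upper density is
finite. The second restriction was removed there for $p>m$. By the corollary it
is superfluous for every $p>1$.
\end{remark}

\end{document}
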